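\documentclass[12pt]{amsart}
\calclayout
\usepackage{amsmath,amsthm,amssymb}
\usepackage{enumitem}
\usepackage[colorlinks=true,allcolors=blue]{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}[section]
\newtheorem{theoremm}[proposition]{Theorem}
\newtheorem{lemma}[proposition]{Lemma}
\newtheorem{condition}{Condition}[section]
\numberwithin{equation}{section}

\DeclareMathOperator{\diver}{div}
\DeclareMathOperator{\curl}{curl}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\osc}{osc}
\DeclareMathOperator{\supp}{supp}
\newcommand{\ep}{\varepsilon}
\newcommand{\de}{\delta}
\newcommand{\ga}{\gamma}
\newcommand{\lep}{{|\log\ep|}}
\newcommand{\llep}{\log\lep}
\newcommand{\RR}{\mathbb R}
\newcommand{\DD}{\mathbb D}
\newcommand{\Rz}{\mathrm R_0}
\newcommand{\He}{H_{0,\mathrm{ex}}}
\newcommand{\Hc}{H_{c_1}^0}
\newcommand{\F}{\mathcal F}
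\newcommand{\G}{\mathcal G}
\newcommand{\LL}{\mathcal L}
\newcommand{\PP}{\mathcal P}
\newcommand{\E}{\mathcal E}
\newcommand{\n}{\vec n}
\newcommand{\pr}[1]{\langle #1\rangle}

\title[Many vortex lines in 3D Ginzburg--Landau]{Many vortex lines in the 3D Ginzburg--Landau model: bounded density, lamination, and onset above the first critical field}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We describe minimizers of the three-dimensional magnetic Ginzburg--Landau energy whose number of vortex lines diverges as $\ep\to0$, for applied fields between the first critical field $H_{c_1}$ and any multiple of $\lep$. The mean-field vorticity of Baldo, Jerrard, Orlandi, and Soner is a priori only a measure. We prove that it is a bounded function, and that it is laminated by disjoint $C^2$ arcs which cross the sample and meet its boundary orthogonally. From this we derive a quantitative mean-field limit, uniform down to $H_{c_1}$, and show that all but a small part of the vortex filaments of a minimizer follow these arcs. These results need no symmetry or nondegeneracy. When the isoflux problem has a unique nondegenerate maximizer, as we show it does in every ball under a uniform field, we also find the asymptotic number of filaments in the whole range $\llep\ll h_{\mathrm{ex}}-H_{c_1}\ll\lep$. If moreover $h_{\mathrm{ex}}-H_{c_1}\gg(\llep)^2$, they fill a thin tube whose cross-sections are uniformly covered ellipses.
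\end{abstract}
\maketitle

\section{Introduction}

\subsection{Setup and problem}
A superconductor occupying a region $\Omega\subset\RR^3$, in an applied magnetic field $h\He$ of intensity $h=h_{\mathrm{ex}}>0$, has the Ginzburg--Landau energy
\[
GL_\ep(u,A)=\frac12\int_\Omega|\nabla_Au|^2+\frac1{2\ep^2}(1-|u|^2)^2+\frac12\int_{\RR^3}|\curl A-h\He|^2 .
\]
Here $u\in H^1(\Omega,\mathbb C)$, $A\in H^1_{\mathrm{loc}}(\RR^3,\RR^3)$, $\nabla_A=\nabla-iA$, and $\ep$ is small. The current and the vorticity of a configuration are
\[
j(u,A)=(iu,\nabla_Au),\qquad \mu(u,A)=\curl j(u,A)+\curl A .
\]
Throughout, $\Omega$ is bounded and simply connected, with smooth connected boundary and outer normal $\n$. The field $\He\in L^2_{\mathrm{loc}}(\RR^3,\RR^3)$ is divergence-free and smooth near $\overline\Omega$. In $\Omega$ it is curl-free and not identically zero. This covers uniform fields and fields created by currents outside the sample.

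In two dimensions, minimizers with $h=O(\lep)$ go through three regimes after the first critical field $H_{c_1}$ is passed; see \cite{SS07}. First there is a bounded number of vortices. Then the number diverges, while the vortices remain confined to a shrinking patch. Finally they occupy a fixed part of the sample, with a bounded density given by an obstacle problem \cite{SS00}. The three-dimensional counterpart of this theory is raised as an open problem in \cite[Section 1.1]{Rom19b}.

The first regime is now well understood in 3D. The leading order of $H_{c_1}$ was found in \cite{ABM,BJOS13} and refined in \cite{Rom19a}. Rom\'an, Sandier, and Serfaty \cite{RSS23} proved, under a nondegeneracy condition, that the vorticity stays bounded for $h\le H_{c_1}+O(\llep)$. In \cite{RSS25} they determined the number and the interaction of the filaments in that range; see also \cite{CJ}.

For the third regime, Baldo, Jerrard, Orlandi, and Soner \cite{BJOS12,BJOS13} derived a mean-field model by $\Gamma$-convergence, in agreement with the formal work \cite{Cha}. They recast it as a nonlocal vector-valued obstacle problem. Their limiting vorticity is a measure. This leaves open whether it can concentrate on sheets or curves, and whether it can contain closed or infinitely long vortex lines. Their convergence has no rate, so it does not describe the second regime. To our knowledge that regime has not been treated in 3D.

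This paper deals with the second and third regimes. We prove a regularity theorem for the mean-field problem and deduce the other results from it.

\subsection{The mean-field problem}
For $\tau>0$, the functional of \cite{BJOS12}, normalized by $h^2$, is
\[
\F_\tau(v,A)=\frac12\int_\Omega|v-A|^2+\tau|\curl v|(\Omega)+\frac12\int_{\RR^3}|\curl A-\He|^2 .
\]
The parameter $\tau$ is a line tension and stands for $\lep/(2h)$. By strict convexity, the fields
\[
j_\tau=v-A,\qquad H_\tau=\curl A,\qquad\mu_\tau=\curl v
\]
are the same for all minimizers. We set $e(\tau)=\min\F_\tau$ and $M(\tau)=|\mu_\tau|(\Omega)$, and define $B_\tau$ by
\[
\curl B_\tau=-j_\tau,\quad\diver B_\tau=0\quad\text{in }\Omega,\qquad B_\tau\times\n=0\quad\text{on }\partial\Omega .
\]
Minimizing under the constraint $\curl v=0$ gives the Meissner state. We denote its fields by $j_0,H_0,B_0$; this index does not mean $\tau=0$.

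By a \emph{curve} we mean an oriented Lipschitz curve $\ga$ in $\overline\Omega$ of length $|\ga|>0$, not necessarily simple. Unless stated otherwise it is parametrized by arclength. It is an \emph{arc} if both endpoints lie on $\partial\Omega$, and a \emph{loop} if it is closed. We identify curves with vector measures, and write $\pr{B,\cdot}$ for the pairing of a field $B$ with a vector measure. The isoflux problem of \cite{Rom19a,RSS23} and the leading order of $H_{c_1}$ are
\[
\Rz=\sup_{\ga\text{ arc or loop}}\frac{\pr{B_0,\ga}}{|\ga|}>0,\qquad\Hc=\frac{\lep}{2\Rz}.
\]
One has $\mu_\tau=0$ exactly when $\tau\ge\Rz$. Our first theorem says that for smaller $\tau$ the vorticity is a bounded function, made of solutions of the isoflux problem for the self-consistent field $B_\tau$.

\begin{theorem}\label{thm:structure}
\begin{enumerate}[leftmargin=*,font=\normalfont]
\item For every $\tau>0$ we have $\mu_\tau\in L^\infty(\Omega)$, and $B_\tau\in W^{2,p}(\Omega)$ for all $p<\infty$, with bounds independent of $\tau$. If $\partial\Omega$ has nonnegative mean curvature, then
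$\|\mu_\tau\|_{L^\infty(\Omega)}\le\|H_\tau\|_{L^\infty(\Omega)}$.
\item Let $\tau\le\Rz$. The maximum of $\pr{B_\tau,\ga}/|\ga|$ over arcs is $\tau$, and the supremum over loops is strictly smaller. The set $\LL_\tau$ of maximizing arcs is compact in $C^1$. Its elements are embedded, of class $C^{2,\beta}$ for all $\beta<1$, and pairwise disjoint in $\Omega$. They meet $\partial\Omega$ only at their endpoints, where they are orthogonal to it, and they solve
\begin{equation}\label{ode}
\tau\ga''=\ga'\times j_\tau(\ga).
\end{equation}
\item For $\tau\le\Rz$ there is a finite measure $m_\tau$ on $\LL_\tau$ such that
\begin{equation}\label{lamination}
\mu_\tau=\int_{\LL_\tau}\ga\,dm_\tau(\ga),\qquad M(\tau)=\int_{\LL_\tau}|\ga|\,dm_\tau(\ga).
\end{equation}
The arcs of $\LL_\tau$ avoid a nonempty open subset of $\Omega$.
\end{enumerate}
\end{theorem}

We call the elements of $\LL_\tau$ \emph{lines}. Boundedness is the regularity known in two dimensions, where the density jumps across the free boundary. The curvature equation for the filaments goes back to \cite{BJOS12}. The case $\tau=\Rz$ of (2) answers, for our applied fields, the questions on loops and on regularity asked in \cite[Section 1.2]{RSS23}.

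\subsection{Formal derivation of the density bound}
By convex duality, $B_\tau$ differs by a gradient from a field $\xi$ with $|\xi|\le\tau$. Write $\mu_\tau=\rho t$ with $|t|=1$. Where $\rho>0$ we have $\xi=\tau t$, and therefore
\[
\rho t+\tau\curl\curl t=H_\tau,\qquad\diver(\rho t)=0 .
\]
Multiply the first equation by $t$ and eliminate $\diver t$ with the second. This gives
\[
\tau\,(t\cdot\nabla)^2\log\rho=\rho-H_\tau\cdot t+\tau|\nabla t|^2 .
\]
So $\rho$ obeys a maximum principle along each vortex line: at an interior maximum, $\rho\le|H_\tau|$. Moreover $H_\tau+\xi$ is a gradient. Along a closed line the right-hand side would then have positive integral, which is impossible.

The structure behind this computation is the one found by Uhlenbeck \cite{Uhl} for nonlinear Hodge systems. The scalar analogue of our bound is the Lipschitz estimate for total variation denoising \cite{CCN,Por}. We make the bound rigorous, up to the boundary, through a weighted integral inequality for a penalized dual problem. The lines are then studied with calibrations, in the spirit of Mather's theory \cite{Mat,Ban}.

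\subsection{Main results on Ginzburg--Landau}
Let $\|\cdot\|_*$ be the norm dual to the space of Lipschitz fields that are normal on $\partial\Omega$. Rom\'an's construction \cite{Rom19b}, recalled in Theorem \ref{thm:roman}, associates with a minimizer a measure $\nu_\ep=2\pi\sum_i\Gamma_i$ on $\Omega$. The $\Gamma_i$ are arcs and loops, the mass is $|\nu_\ep|=2\pi\sum_i|\Gamma_i|$, and $\|\mu(u,A)-\nu_\ep\|_*\to0$. We call the $\Gamma_i$ the \emph{filaments} of the minimizer. Two curves are \emph{$\eta$-close} if their lengths, and their constant speed parametrizations on $[0,1]$, differ by at most $\eta$.

\begin{theorem}\label{thm:meanfield}
For every $\Lambda>0$ there are $C,\ep_0>0$ with the following property. Let $\ep<\ep_0$ and $h\le\Lambda\lep$, and set
\[
\tau=\frac{\lep}{2h},\qquad\E=\big(hM(\tau)+\llep\big)\llep .
\]
Then every minimizer $(u,A)$ of $GL_\ep$ satisfies
\begin{equation}\label{energy}
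|GL_\ep(u,A)-h^2e(\tau)|\le C\E
\end{equation}
and
\begin{multline}\label{rates}
\|\curl A-hH_\tau\|_{L^2(\RR^3)}+\|j(u,A)-hj_\tau\|_{L^1(\Omega)}\\
+\|\mu(u,A)-h\mu_\tau\|_*+\big||\nu_\ep|-hM(\tau)\big|\le C\sqrt\E .
\end{multline}
Suppose also that $\tau\to\tau_*\le\Rz$ as $\ep\to0$, and let $\eta>0$. For small $\ep$, the filaments that are not $\eta$-close to a line of $\LL_{\tau_*}$ have total length at most $C_\eta\E/h$.
\end{theorem}

When $\tau_*<\Rz$, the relative error in \eqref{rates} is $O(\sqrt{\llep/\lep})$. The filaments then have total length of order $\lep$, of which only $O(\llep)$ fails to follow the lines.

To describe the second regime precisely we use the hypothesis of \cite{RSS25}. Let $\Gamma_0\in\LL_{\Rz}$ have length $L$. It is smooth, because $B_0$ is. Choose tube coordinates $\Psi(x,z)$ on a neighborhood of $\Gamma_0$ in $\overline\Omega$, where $x$ is in a small disc of $\RR^2$ and $z\in[0,L]$. We require that $\Psi(0,z)=\Gamma_0(z)$, that $D\Psi(0,z)\in SO(3)$, and that both bases of the cylinder are mapped into $\partial\Omega$. For $U:[0,L]\to\RR^2$ small in $C^1$, set $\Gamma_U(z)=\Psi(U(z),z)$. Taylor's formula gives
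\begin{equation}\label{taylor}
\Rz|\Gamma_U|-\pr{B_0,\Gamma_U}=q(U)+O\big(\|U\|_{C^1}\|U\|_{H^1}^2\big).
\end{equation}
Here $q(U)=\int_0^L\frac{\Rz}2|U'|^2+U'\cdot q_1U+U\cdot q_2U$, with smooth matrices $q_1(z)$ and $q_2(z)$.

\begin{condition}[Nondegeneracy]\label{cond}
The set $\LL_{\Rz}$ consists of one line $\Gamma_0$, and $q$ is positive definite on $H^1((0,L),\RR^2)$.
\end{condition}

The lower order terms of $q$ are compact, so $q$ is then coercive. For an invertible $2\times2$ matrix $Y$, set
\[
\Theta(Y)=\frac{\Sigma^{-1}}{2\pi\tr\Sigma},\qquad\Sigma=(YY^T)^{1/2}.
\]
We show in Lemma \ref{lem:ellipse} that there is a smooth map $Y:[0,L]\to GL_2(\RR)$ such that
\begin{equation}\label{envelope}
q(U)\ge\int_0^LU\cdot\Theta(Y)U\quad\text{for all }U,\text{ with equality for the columns of }Y.
\end{equation}
In particular $Y$ solves a second order boundary value problem. With $\DD$ the unit disc, the ellipses $E_z=Y(z)\DD$ are uniquely determined by \eqref{envelope}.

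\begin{theorem}\label{thm:onset}
Assume $\llep\ll h-\Hc\ll\lep$, and set
\[
N_\ep=\frac{2\Rz\,(h-\Hc)}{\log\big(\lep/(h-\Hc)\big)},\qquad r_\ep=\sqrt{\frac{2\pi N_\ep}h},
\]
so that $N_\ep\to\infty$ and $r_\ep\to0$. Let $(u,A)$ minimize $GL_\ep$.
\begin{enumerate}[leftmargin=*,font=\normalfont]
\item For small $\ep$, we have $cN_\ep\le|\nu_\ep|\le C(h-\Hc)$, where $c,C>0$ depend only on $\Omega$ and $\He$.
\item Under Condition \ref{cond}, the number of filaments is asymptotic to $N_\ep$, in the sense that
\[
\frac{|\nu_\ep|}{2\pi N_\ep}\to L\qquad\text{and}\qquad\Big\|\frac{\mu(u,A)}{2\pi N_\ep}-\Gamma_0\Big\|_*\to0 .
\]
\item If in addition $h-\Hc\gg(\llep)^2$, then for every $f\in C^1_c(\RR^2\times(0,L))$, in tube coordinates,
\[
\frac1{2\pi N_\ep}\Big\langle f\Big(\frac x{r_\ep},z\Big)\nabla z,\ \mu(u,A)\Big\rangle\to\int_0^L\frac1{|E_z|}\int_{E_z}f(x,z)\,dx\,dz .
\]
\end{enumerate}
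\end{theorem}

Parts (1) and (2) cover the whole gap between \cite{RSS23,RSS25} and \cite{BJOS13}. Part (1) needs no nondegeneracy, which appears to fail in elongated ellipsoids \cite{BLR}. It shows that the range of bounded vorticity in \cite{RSS23} cannot be enlarged in any of our domains. The tube in (3) is an analogue of the Kapchinskij--Vladimirskij beam of accelerator physics \cite{KV}: both rest on the fact that a uniformly charged ellipse creates a linear field inside itself.

Condition \ref{cond} was checked in \cite{RSS25} for small balls. It holds for all balls.

\begin{proposition}\label{prop:ball}
Let $\Omega$ be the ball of radius $R$ centered at $0$ and let $\He=\hat z$. Then Condition \ref{cond} holds, with $\Gamma_0$ the vertical diameter. At height $z\in[-R,R]$ the ellipse is a disc, whose radius $y(z)$ solves
\[
-\Rz y''+b(|z|)y=\frac1{2\pi y},\qquad y'(\pm R)=\pm\frac{y(\pm R)}R,
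\]
where $b(s)=\frac{3R}{2s^2\sinh R}\big(\cosh s-\frac{\sinh s}s\big)$.
\end{proposition}

We leave two questions open. One is the regularity of the free boundary $\partial\supp\mu_\tau$. The other is whether Theorem \ref{thm:onset}(3) also holds when $h-\Hc=O((\llep)^2)$; the error in Theorem \ref{thm:roman} is too large to decide this.

\medskip\noindent
{\bf Plan of the paper.} Section \ref{sec:bound} contains the density bound, and Section \ref{sec:lines} completes the proof of Theorem \ref{thm:structure}. Theorems \ref{thm:meanfield} and \ref{thm:onset} are proved in Sections \ref{sec:GL} and \ref{sec:onset}. Section \ref{sec:ball} treats the ball.

\section{Bounded density for the mean-field problem}\label{sec:bound}

We write $d(x)=\dist(x,\partial\Omega)$, and $\|\cdot\|$ for the $L^2$ norm on the natural domain of a field. Constants $c,C>0$ may depend on $\Omega$ and $\He$.

\subsection{London states}
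We use three standard facts.

(a) For $1<p<\infty$, the system $-\Delta B=f$ in $\Omega$, with $B\times\n=0$ and $\diver B=0$ on $\partial\Omega$, has a unique solution $\G f$. The operator $\G$ is self-adjoint and bounded from $L^p$ to $W^{2,p}$ \cite{Sch}. Its kernel satisfies \cite{Sol}
\begin{equation}\label{green}
|G(x,y)|\le C|x-y|^{-1},\qquad|\nabla_xG(x,y)|\le C|x-y|^{-2}.
\end{equation}

(b) Every $\xi\in H_0(\curl,\Omega)$ can be written $\xi=B+\nabla\phi$ with $\phi\in H^1_0(\Omega)$, $\diver B=0$ and $\|B\|_{H^1}\le C\|\curl\xi\|$. If $\xi,w\in H^1(\Omega)$ are normal on $\partial\Omega$, then
\begin{equation}\label{gaffney}
\int_\Omega\curl\xi\cdot\curl w=\int_\Omega\big(\nabla\xi:\nabla w-\diver\xi\,\diver w\big)+\int_{\partial\Omega}\kappa\,(\xi\cdot\n)(w\cdot\n).
\end{equation}
Here $\kappa$ is the sum of the principal curvatures, positive for a ball. See \cite{ABDG}.

(c) Let $\PP\xi$ be the orthogonal projection in $L^2(\RR^3)$ of $\xi\mathbf 1_\Omega$ onto divergence-free fields. For $\xi$ as in (b), $\PP\xi=\PP B$ is the Biot--Savart field of $\mathbf 1_\Omega\curl\xi$. Hence
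\begin{equation}\label{proj}
\|\PP\xi\|_{L^6}\le C\|\curl\xi\|,\qquad\|\PP\xi\|_{C^{0,1/2}(\overline\Omega)}\le C\|\curl\xi\|_{L^6}.
\end{equation}

We note two consequences of (a). If $\psi\in C_c^\infty(\Omega)$, then $\G\nabla\psi=\nabla\psi_1$, where $-\Delta\psi_1=\psi$ and $\psi_1=0$ on $\partial\Omega$. By self-adjointness, $\diver\G f=0$ whenever $f$ is divergence-free or is an arc. In these cases $\curl\curl\G f=f$.

Next, $G^{\mathrm r}(x,y)=G(x,y)-\mathrm{Id}/(4\pi|x-y|)$ is harmonic in $x$. It is bounded by $C/|x-y|$, and therefore by $C/d(y)$ by the maximum principle. Since $d(x)\le d(y)+|x-y|$, we obtain the first of the bounds
\begin{equation}\label{regular}
|G^{\mathrm r}(x,y)|\le\frac C{|x-y|+d(x)},\qquad|\nabla_xG^{\mathrm r}(x,y)|\le\frac C{(|x-y|+d(x))^2}.
\end{equation}
The second follows from \eqref{green} if $|x-y|\ge d(x)$, and from the interior gradient estimate otherwise.

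A \emph{London state} consists of a divergence-free $B\in H^2(\Omega)$ that is normal on $\partial\Omega$, together with
\[
j=-\curl B,\qquad H=\He-\PP B,\qquad\mu=\curl j+H\ \text{ in }\Omega .
\]
Then $B=\G(H-\mu)$. The state defines a pair $(v,A)$ through $\curl A=H$ and $v=A+j$. For two London states, integration by parts gives
\begin{equation}\label{difference}
\|j-\tilde j\|^2+\|H-\tilde H\|^2=\pr{B-\tilde B,\tilde\mu-\mu}.
\end{equation}
If $B\in C^1(\overline\Omega)$ and $\F_\tau(\tilde v,\tilde A)<\infty$, expanding the squares gives
\begin{multline}\label{splitMF}
\F_\tau(\tilde v,\tilde A)=\tfrac12\|j\|^2+\tfrac12\|\PP B\|^2+\pr{B,\mu}+\tfrac12\|\tilde v-\tilde A-j\|^2+\tfrac12\|\curl\tilde A-H\|^2\\
+\tau|\curl\tilde v|(\Omega)-\pr{B,\curl\tilde v}.
\end{multline}
Here $\int\tilde v\cdot\curl B=\pr{B,\curl\tilde v}$ is justified by cutting off $B$ near $\partial\Omega$, since $|\nabla d\times B|\le Cd$.

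By the Lax--Milgram lemma and \eqref{difference}, exactly one London state has $\mu=0$. It is smooth on $\overline\Omega$ by bootstrapping, because $\PP B-B$ is the gradient of a single layer potential with density $\pm B\cdot\n$. By \eqref{splitMF} it is the Meissner state.

\subsection{The density bound}
\begin{proposition}\label{prop:bound}
For each $\tau>0$ there are a London state and a Lipschitz function $\phi$ vanishing on $\partial\Omega$ such that
\begin{equation}\label{calib}
|B+\nabla\phi|\le\tau\ \text{ a.e.},\qquad\pr{B,\mu}=\tau\int_\Omega|\mu|,
\end{equation}
and $\|\mu\|_{L^\infty}+\|H\|_{L^\infty(\Omega)}\le C(1+\tau)$. If $\kappa\ge0$, then $\|\mu\|_{L^\infty}\le\|H\|_{L^\infty(\Omega)}$.
\end{proposition}

\begin{proof}
{\bf Step 1. Penalization.} We penalize a dual problem of the kind used in \cite{BS,BJOS13}. For $k\ge1$ let $\xi$ minimize over $H_0(\curl,\Omega)$ the strictly convex, coercive functional
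\[
\frac12\|\curl\xi\|^2+\frac12\|\PP\xi\|^2+\int_\Omega\Big(\frac{|\xi|^2}{2k}+\frac k2(|\xi|-\tau)_+^2-\He\cdot\xi\Big).
\]
We omit the index $k$ until Step 3. Set $a=|\xi|$, $t=\xi/a$, and
\[
\rho=\frac ak+k(a-\tau)_+,\qquad\mu=\rho t,\qquad H=\He-\PP\xi .
\]
The Euler--Lagrange equation is
\begin{equation}\label{EL}
\curl\curl\xi+\mu=H\quad\text{in }\Omega .
\end{equation}
In particular $\diver\mu=0$. Write $\xi=B+\nabla\phi$ as in (b). Then $B=\G(H-\mu)$ is a London state with field $H$ and vorticity $\mu$. Test \eqref{EL} with $\xi$ and use $\int\He\cdot\xi=\int\He\cdot B\le C\|\curl\xi\|$. We get
\begin{equation}\label{basic}
\|\curl\xi\|^2+\|\PP\xi\|^2+\int_\Omega a\rho\le C .
\end{equation}

The map $\xi\mapsto\mu$ of $\RR^3$ is Lipschitz and strongly monotone. So $\diver\mu=0$ is a uniformly elliptic scalar equation for $\phi\in H_0^1$, with datum $B\in H^2$. The difference quotient method gives $\phi\in H^2(\Omega)$; see \cite[Chapter 8]{Giu}. Hence $\xi$ and $\mu$ belong to $H^1(\Omega)$ and are normal on $\partial\Omega$.

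Write $a=\alpha(\rho)$. The function $\alpha$ is increasing and concave with $\alpha(0)=0$, and
\begin{equation}\label{alpha}
\rho\alpha'\le a\le\tau+\rho/k,\qquad\alpha'\le1/k\ \text{ where }\rho>\tau/k .
\end{equation}

\medskip\noindent
{\bf Step 2. A weighted inequality.} Fix $\theta\in C^\infty(\overline\Omega)$ with $\partial_{\n}\theta\le\kappa$, taking $\theta=0$ if $\kappa\ge0$. Set $K=\max(|D^2\theta|+\frac14|\nabla\theta|^2)$. Let $F:\RR\to[0,1]$ be Lipschitz, nondecreasing, and constant near $-\infty$. Put $s=\log\rho+\theta$ and $g=F(s)$. We claim that
\begin{equation}\label{key}
\int_\Omega g\rho^2\le\int_\Omega g\rho\,(|H|+Ka)+K\int_\Omega\alpha'(\rho)F'(s)\rho^2 .
\end{equation}

The field $w=g\mu$ is in $H^1$ and is normal on $\partial\Omega$, where $(\xi\cdot\n)(w\cdot\n)\ge0$. Therefore the boundary term in \eqref{gaffney} is at least
\[
\int_{\partial\Omega}(\xi\cdot\nabla\theta)(w\cdot\n)=\int_\Omega\diver\big((\xi\cdot\nabla\theta)w\big).
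\]
Thus $\int\curl\xi\cdot\curl w\ge\int I$, where
\[
I=\nabla\xi:\nabla w-(\diver\xi-\xi\cdot\nabla\theta)\diver w+w\cdot\nabla(\xi\cdot\nabla\theta).
\]
We have $I=0$ a.e.\ on $\{\xi=0\}$. Elsewhere, write $\partial_t=t\cdot\nabla$ and $\nabla^\perp=\nabla-t\partial_t$. From $\diver\mu=0$ we obtain
\[
\diver w=\rho\,\partial_tg,\qquad\diver t=-\partial_t\log\rho,\qquad\diver\xi-\xi\cdot\nabla\theta=\partial_ta-a\,\partial_ts .
\]
Also $\nabla\xi:\nabla w=g\nabla\xi:\nabla\mu+\rho\nabla a\cdot\nabla g$. Hence
\[
I=\big[g\nabla\xi:\nabla\mu+w\cdot\nabla(\xi\cdot\nabla\theta)\big]+a\rho F'(s)(\partial_ts)^2+\rho\,\nabla^\perp a\cdot\nabla^\perp g .
\]
The middle term is nonnegative. By \eqref{alpha},
\[
\nabla\xi:\nabla\mu=\frac{|\nabla a|^2}{\alpha'}+a\rho|\nabla t|^2\ge\frac\rho a|\nabla\xi|^2 .
\]
So the bracket is at least
\[
g\rho\Big(\frac{|\nabla\xi|^2}a-|\nabla\xi||\nabla\theta|-a|D^2\theta|\Big)\ge-Kg\rho a .
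\]
The last term equals $\rho^2\alpha'F'\,\nabla^\perp\log\rho\cdot(\nabla^\perp\log\rho+\nabla^\perp\theta)$, which is at least $-K\rho^2\alpha'F'$. Testing \eqref{EL} with $w$ now gives \eqref{key}.

\medskip\noindent
{\bf Step 3. Passage to the limit.} With $F\equiv1$, \eqref{key} and \eqref{basic} give $\|\mu_k\|\le C$. Hence $B_k$ is bounded in $H^2$, and $H_k$ is bounded in $C^{0,1/2}(\overline\Omega)$ by \eqref{proj}. Also $\xi_k$ is bounded in $L^2$ by \eqref{alpha}. Along a subsequence, the London states converge weakly to a London state $(B,j,H,\mu)$, with $H_k\to H$ uniformly on $\overline\Omega$ and $\phi_k\rightharpoonup\phi$ in $H_0^1$.

By \eqref{alpha}, $|B+\nabla\phi|\le\tau$. Since $\rho_k\le\tau/k$ where $a_k\le\tau$,
\[
\pr{B_k,\mu_k}=\int_\Omega a_k\rho_k\ge\tau\int_\Omega|\mu_k|-\frac{\tau^2|\Omega|}k .
\]
Thus $\pr{B,\mu}\ge\tau\int|\mu|$. The opposite inequality holds because $\pr{B,\mu}=\int(B+\nabla\phi)\cdot\mu$. This proves \eqref{calib}.

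Now let $T>T_0:=\max_{\overline\Omega}e^\theta(|H|+K\tau)$ and take $F(s)=\min\{(s-\log T)_+,1\}$. Where $g>0$ we have $\rho_k>Te^{-\theta}$. For large $k$, \eqref{alpha} shows that on this set $\alpha'\le1/k$ and $|H_k|+Ka_k\le(1-c)\rho_k$, with $c>0$ independent of $k$. So \eqref{key} gives $\int g\rho_k^2\to0$. Hence $\mu_k\mathbf 1_{\{e^\theta\rho_k>T'\}}\to0$ in $L^2$ for each $T'>T$. We conclude that $e^\theta|\mu|\le T_0$ a.e., which gives both bounds.
\end{proof}

Since $B=\G(H-\mu)$, we have $B\in W^{2,p}$ for every $p<\infty$. In particular $B\in C^{1,\beta}(\overline\Omega)$ for every $\beta<1$.

\subsection{Calibration and dependence on the tension}
With $B$ and $\phi$ as above, define the \emph{defect} of a curve $\ga$ from $x$ to $y$ by
\[
D_\tau(\ga)=\tau|\ga|-\pr{B,\ga}-\phi(y)+\phi(x).
\]
It is additive under concatenation. For arcs and loops the terms in $\phi$ drop out.

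\begin{lemma}\label{lem:calib}
Every curve has $D_\tau(\ga)\ge0$. Every finite divergence-free vector measure $\nu$ on $\Omega$ satisfies $\pr{B,\nu}\le\tau|\nu|(\Omega)$.
\end{lemma}

\begin{proof}
Mollifying with a locally finite partition of unity gives $\phi_i\in C^\infty(\Omega)$ with $|\phi_i-\phi|\le d/i$ and $|B+\nabla\phi_i|\le\tau+1/i$. This proves $D_\tau\ge0$ for curves in $\Omega$. For a general curve it follows that $B\cdot\ga'+(\phi\circ\ga)'\le\tau$ a.e.\ on $\{\ga\in\Omega\}$. On $\{\ga\in\partial\Omega\}$ the left-hand side vanishes a.e. This proves the first claim.

Since $|\phi_i|\le Cd$ and $|\nu|(\{0<d<\eta\})\to0$ as $\eta\to0$, a cutoff near $\partial\Omega$ shows that $\pr{\nabla\phi_i,\nu}=0$. The second claim follows.
\end{proof}

By \eqref{splitMF}, \eqref{calib} and this lemma, the London state of Proposition \ref{prop:bound} minimizes $\F_\tau$. It is therefore $(B_\tau,j_\tau,H_\tau,\mu_\tau)$.

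\begin{lemma}\label{lem:lip}
For $\sigma,\tau$ in a compact subinterval of $(0,\infty)$,
\[
\|j_\sigma-j_\tau\|+\|H_\sigma-H_\tau\|+|M(\sigma)-M(\tau)|\le C|\sigma-\tau| .
\]
The map $\tau\mapsto B_\tau$ is continuous into $C^1(\overline\Omega)$. The function $e$ is concave, with $e'=M$.
\end{lemma}

\begin{proof}
Let $Q=\|j_\sigma-j_\tau\|^2+\|H_\sigma-H_\tau\|^2$. By \eqref{difference}, \eqref{calib} and Lemma \ref{lem:calib},
\[
Q\le(\tau-\sigma)(M(\sigma)-M(\tau)).
\]
The identity $\tau M(\tau)=\pr{B_\tau,\He}-\|\PP B_\tau\|^2-\|j_\tau\|^2$ gives $|M(\sigma)-M(\tau)|\le C(|\sigma-\tau|+\sqrt Q)$. Together these two inequalities prove the estimate. Continuity in $C^1$ then follows from the $W^{2,p}$ bounds. Finally, $e(\sigma)\le e(\tau)+(\sigma-\tau)M(\tau)$ for all $\sigma,\tau$, and $M$ is continuous.
\end{proof}

\section{Vortex lines and proof of Theorem \ref{thm:structure}}\label{sec:lines}

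In this section $\tau$ ranges over a compact subinterval of $(0,\infty)$, on which constants are uniform. We drop the index $\tau$ from the fields. A curve is \emph{calibrated} if its defect is zero. Subcurves and concatenations of calibrated curves are calibrated, and $\LL_\tau$ denotes the set of calibrated arcs.

\begin{proof}[Proof of Theorem \ref{thm:structure}]
{\bf Step 1. Regularity of calibrated curves.} Let $\ga$ be an arc from $x$ to $y$. Then $\pr{B,\ga}=B(x)\cdot(y-x)+O(|\ga|^2)$. Since $B(x)$ is normal and $\n(x)\cdot(y-x)=O(|y-x|^2)$,
\begin{equation}\label{short}
|\pr{B,\ga}|\le C|\ga|^2 .
\end{equation}
So calibrated arcs have length at least $c$, and a calibrated curve meets $\partial\Omega$ at finitely many parameters.

Between these parameters, the curve minimizes $\tau|\ga|-\pr{B,\ga}$ with fixed endpoints. The first variation gives \eqref{ode} in the sense of distributions. Hence each piece is $C^{2,\beta}$ up to its ends, with $|\ga''|\le C$.

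At an end lying on $\partial\Omega$, deform the piece by the flow of a field $V$ tangent to $\partial\Omega$. The defect stays nonnegative and $\phi$ stays zero at that end. Therefore $(\tau\ga'-B)\cdot V=0$ there. So a calibrated curve arrives at $\partial\Omega$ with tangent $\n$ and leaves it with tangent $-\n$.

If it did both at an interior parameter $s_0$, then $|\ga(s_0+s)-\ga(s_0-s)|=o(s)$. The defect on $[s_0-s,s_0+s]$ would be $2\tau s+o(s)>0$. Thus calibrated curves touch $\partial\Omega$ at most at their endpoints. In particular they have no corners.

\medskip\noindent
{\bf Step 2. Decomposition of the vorticity.} Since $\mu$ is bounded and divergence-free, $\mu\mathbf 1_\Omega$ is a normal current with boundary on $\partial\Omega$. Fix $\ell_0\ge1$. By Smirnov's theorems \cite[Theorems A and C]{Smi},
\[
\mu\mathbf 1_\Omega=\int\ga\,dm+\int\ga\,dm',\qquad M(\tau)=\int|\ga|\,d(m+m').
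\]
Here $m$ is carried by arcs, $m'$ is a finite measure carried by curves of length $\ell_0$, and $\int\ga\,dm'$ has no boundary. Consequently
\[
\int D_\tau\,d(m+m')=\tau M(\tau)-\pr{B,\mu}=0 .
\]
So almost all of these curves are calibrated, and they have length at least $c$.

Let $\ga$ be any calibrated curve and $s$ an interior parameter. We claim that
\begin{equation}\label{sign}
\mu\cdot\ga'(s)\ge0\quad\text{a.e.\ in a neighborhood of }\ga(s).
\end{equation}
If not, the decomposition provides calibrated curves $\ga_i$ of length at least $c$ and parameters $s_i$ with $\ga_i(s_i)\to\ga(s)$ and $\ga_i'(s_i)\cdot\ga'(s)<0$. Take subcurves of length $c/2$ that start or end at $s_i$. A subsequence converges in $C^1$ to a calibrated curve that starts or ends at $\ga(s)$, with a tangent different from $\ga'(s)$. Joining it to one half of $\ga$ gives a calibrated curve with a corner, contrary to Step 1.

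\medskip\noindent
{\bf Step 3. Bound on the length.} Let $\ga:[0,\ell]\to\Omega$ be calibrated, with $\ell\ge2$, and set $\chi(s)=\min\{1,s,\ell-s\}$. For small $y\in\RR^3$, the curve $\ga_y=\ga+\chi y$ has the same endpoints as $\ga$. Hence
\begin{equation}\label{translate}
\pr{B,\ga_y}-\pr{B,\ga}\le\tau(|\ga_y|-\ell).
\end{equation}
We average over the ball $|y|<r$ and let $r\to0$. The right-hand side has average $\frac25\tau r^2+o(r^2)$. On the left,
\[
\pr{B,\ga_y}=\int_0^\ell B(\ga+\chi y)\cdot\ga'+\int_0^\ell\chi'B(\ga+\chi y)\cdot y .
\]
The second integral has average $o(r^2)$, because $B$ is $C^1$ and divergence-free.

For the first integral, recall that $\Delta B=\mu-H$ is bounded. By the mean value formula, the average of $r^{-2}(B(\ga+\chi y)-B(\ga))\cdot\ga'$ is uniformly bounded. By \eqref{sign}, its lower limit at each $s\in(0,\ell)$ is at least $-\frac1{10}\chi^2H(\ga)\cdot\ga'$. Fatou's lemma and \eqref{translate} give
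\[
-\int_0^\ell\chi^2H(\ga)\cdot\ga'\le4\tau .
\]
Since $\curl\He=0$ in $\Omega$, we have $H+B=\nabla\omega$ there, with $\omega$ Lipschitz. Since $\ga$ is calibrated, $-H\cdot\ga'=\tau-((\phi+\omega)\circ\ga)'$. An integration by parts yields
\[
\tau(\ell-2)\le4\tau+\osc(\phi+\omega).
\]
With Step 1, this shows that every calibrated curve has length at most some $L_{\max}\le C$.

\medskip\noindent
{\bf Step 4. Conclusion.} Taking $\ell_0>L_{\max}$ in Step 2 forces $m'=0$. This proves \eqref{lamination}. By \eqref{difference} and \eqref{lamination},
\[
\|j_\tau-j_0\|^2+\|H_\tau-H_0\|^2=\pr{B_0-B_\tau,\mu_\tau}\le(\Rz-\tau)M(\tau).
\]
So the minimizer is the Meissner state when $\tau\ge\Rz$. With Proposition \ref{prop:bound}, this proves (1). Conversely, $\mu_\tau=0$ implies $B_\tau=B_0$, and then $\tau\ge\Rz$ by Lemma \ref{lem:calib}. Thus $\LL_\tau\neq\emptyset$ for $\tau<\Rz$.

The bounds on length and curvature and the continuity of $\tau\mapsto B_\tau$ show that
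\begin{equation}\label{compact}
\{(\tau,\ga):\tau_0\le\tau\le\Rz,\ \ga\in\LL_\tau\}\quad\text{is compact in }\RR\times C^1
\end{equation}
for every $\tau_0>0$. In particular $\LL_{\Rz}\ne\emptyset$.

A calibrated loop could be run through arbitrarily many times, contrary to Step 3. So lines are embedded. If two lines meet in $\Omega$, they have the same tangent there, since their concatenation has no corner. The field $j$ has zero divergence and bounded curl, so it is locally log-Lipschitz. By Osgood's uniqueness theorem for \eqref{ode}, the two lines coincide.

The initial points of lines form a compact subset of $\partial\Omega$, and so do the final points. These sets are nonempty, and they are disjoint by Step 1. They cannot cover the connected set $\partial\Omega$. Hence the union of the lines is a proper compact subset of $\overline\Omega$. The remaining assertion, on loops, is part of the next lemma.
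\end{proof}

\begin{lemma}\label{lem:stable}
Fix $\tau\le\Rz$ and $\eta>0$. There is $c_\eta>0$ such that $D_\tau(\ga)\ge c_\eta|\ga|$ for every loop, and for every arc that is not $\eta$-close to a line of $\LL_\tau$.
\end{lemma}

\begin{proof}
Suppose that $|\ga_i|\to\ell\in(0,\infty)$ and $D_\tau(\ga_i)\to0$. A subsequence of the constant speed parametrizations converges uniformly to some $\ga$, and the circulations converge. Hence $0\le D_\tau(\ga)=\tau(|\ga|-\ell)\le0$. So $\ga$ is calibrated, has length $\ell$, and has constant speed.

It follows that curves of length $L_{\max}+1$ have defect at least $c$. By additivity, $D_\tau(\ga)\ge c|\ga|$ for all longer curves, with a smaller $c$. The same holds for loops, by running through them repeatedly. Short arcs are covered by \eqref{short}. The remaining arcs are covered by the compactness argument above.
\end{proof}

From \eqref{compact} and Theorem \ref{thm:structure}(2) we also obtain, uniformly for $\tau_0\le\tau\le\Rz$ and $\ga\in\LL_\tau$,
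\begin{equation}\label{geometry}
\begin{gathered}
c\le|\ga|\le C,\qquad|\ga''|\le C,\\
|\ga(s)-\ga(s')|\ge c|s-s'|,\qquad d(\ga(s))\ge c\min\{s,|\ga|-s\}.
\end{gathered}
\end{equation}
Since the minimizer does not change for $\tau\ge\Rz$, Lemma \ref{lem:lip} holds uniformly on $[\tau_0,\infty)$.

\section{The mean-field limit and proof of Theorem \ref{thm:meanfield}}\label{sec:GL}

From now on $h\le\Lambda\lep$, $\tau_0=1/(4\Lambda)$, and $\ep$ is small. Constants may depend on $\Lambda$.

\subsection{Upper bound}
We build a test configuration by drawing lines at random from $m_\tau$. For a line $\ga$, set $X_\ga=\curl\G\ga$ and $\varrho_\ga=\dist(\cdot,\ga)$. Then $\curl X_\ga=\ga$ in $\Omega$.

\begin{lemma}\label{lem:self}
For $\tau_0\le\tau\le\Rz$ and $\ga\in\LL_\tau$,
\[
|X_\ga|\le\frac C{\varrho_\ga},\qquad\int_{\{\varrho_\ga>\ep\}}|X_\ga|^2\le\frac{|\ga|}{2\pi}\lep+C .
\]
\end{lemma}

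\begin{proof}
Write $\varrho=\varrho_\ga(x)$, and let $d_\ga(x)$ be the distance from $x$ to the endpoints of $\ga$. Measure arclength $s$ from a point of $\ga$ nearest to $x$. By \eqref{geometry}, $|x-\ga(s)|\ge c(\varrho^2+s^2)^{1/2}$. The first bound then follows from \eqref{green}. We claim that
\begin{equation}\label{pointwise}
|X_\ga|\le\frac1{2\pi\varrho}+C(1+|\log\varrho|)+\frac C{d_\ga}.
\end{equation}
If the nearest point is an endpoint, this follows from the first bound. Otherwise $x-\ga(0)$ is orthogonal to $\ga'(0)$, and the curvature bound gives
\[
\frac{|\ga'(s)\times(x-\ga(s))|}{|x-\ga(s)|^3}\le\frac\varrho{(\varrho^2+s^2)^{3/2}}+\frac C{(\varrho^2+s^2)^{1/2}} .
\]
So the Newtonian part of $G$ contributes at most the first two terms in \eqref{pointwise}. For $y\in\ga$, \eqref{geometry} gives $|x-y|+d(x)\ge c(|x-y|+d_\ga(x))$. By \eqref{regular}, $G^{\mathrm r}$ contributes at most $C/d_\ga$. This proves \eqref{pointwise}.

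The tube $\{\varrho<s\}$ has volume at most $\pi|\ga|s^2+Cs^3$. Hence $\int_{\{\varrho>\ep\}}\varrho^{-2}\le2\pi|\ga|\lep+C$. The other terms in the square of \eqref{pointwise} have bounded integrals, because $1/\varrho$ is bounded in $L^{7/4}$ and $|\log\varrho|+1/d_\ga$ is bounded in $L^{7/3}$.
\end{proof}

\begin{proposition}\label{prop:upper}
There is $C_1>0$ such that $\min GL_\ep\le h^2e(\tau_+)+1$, where $\tau_+=(\lep+C_1)/(2h)$.
\end{proposition}

\begin{proof}
Fix $\sigma\ge\tau_0$ and a minimizer $(v_\sigma,A_\sigma)$ of $\F_\sigma$. Set $m_\sigma=0$ if $\sigma\ge\Rz$. The field $\bar X=\int X_\ga\,dm_\sigma=\curl\G\mu_\sigma$ has curl $\mu_\sigma$. Hence $v_\sigma=\bar X+\nabla\psi$ for some $\psi\in H^1(\Omega)$.

Let $X_\ga^\ep=X_\ga\mathbf 1_{\{\varrho_\ga>\ep\}}$ and $\bar X^\ep=\int X_\ga^\ep\,dm_\sigma$. For small $s$, a line passing within distance $s$ of $x$ has length at least $s$ in the ball of radius $2s$ around $x$. Since $\mu_\sigma$ is bounded, \eqref{lamination} gives $m_\sigma\{\ga:\varrho_\ga(x)\le s\}\le Cs^2$. With Lemma \ref{lem:self}, this yields $|\bar X^\ep-\bar X|\le C\ep$.

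Let $\{\ga_i\}$ be a Poisson process of lines with intensity $\frac h{2\pi}m_\sigma$. It is finite almost surely. The field $2\pi\sum_iX_{\ga_i}$ is curl-free away from the $\ga_i$. Its circulations lie in $2\pi\mathbb Z$, because $\Omega$ is simply connected. It is therefore the gradient of a phase $\vartheta$ defined modulo $2\pi$. Set
\[
f=\min_i\min\{1,(\varrho_{\ga_i}/\ep-1)_+\},\qquad u=fe^{i(\vartheta+h\psi)},\qquad A=hA_\sigma,
\]
with $f=1$ if no line is drawn. Each line contributes at most $C$ to $\int|\nabla f|^2+\ep^{-2}(1-f^2)^2$. Since $f$ vanishes on the $\ep$-tubes,
\[
|\nabla_Au|^2\le|\nabla f|^2+\Big|2\pi\sum_iX^\ep_{\ga_i}-h\bar X+hj_\sigma\Big|^2 .
\]
At each point, $2\pi\sum_iX_{\ga_i}^\ep$ has mean $h\bar X^\ep$ and variance $2\pi h\int|X_\ga^\ep|^2dm_\sigma$. The total mass of $m_\sigma$ is at most $CM(\sigma)$. By Lemma \ref{lem:self}, the expectation of $GL_\ep(u,A)$ is at most
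\[
\frac{h^2}2\big(\|j_\sigma\|^2+\|H_\sigma-\He\|^2\big)+\frac h2(\lep+C_1)M(\sigma)+C\ep h^2,
\]
with $C_1$ independent of $\sigma$. Now take $\sigma=\tau_+$.
\end{proof}

\subsection{\texorpdfstring{$\ep$}{Epsilon}-level estimates and energy splitting}
We use \cite[Theorem 1.1]{Rom19b} in the form stated in \cite[Theorem 4.1]{RSS23}, with $m=2$ and $n=8$.

\begin{theoremm}[Rom\'an]\label{thm:roman}
Suppose that $\int_\Omega|\nabla_Au|^2+\ep^{-2}(1-|u|^2)^2+|\curl A|^2\le C_0\lep^2$. For small $\ep$ there are a set $S\subset\overline\Omega$ and a polyhedral $1$-current $\nu_\ep$ supported in $S$, without boundary in $\Omega$ and with multiplicities in $2\pi\mathbb Z$, such that
\begin{gather*}
|S|\le C_2\lep^{-15},\qquad\|\mu(u,A)-\nu_\ep\|_*\le C_2\lep^{-13},\\
\int_S|\nabla_Au|^2+\frac{(1-|u|^2)^2}{2\ep^2}\ge|\nu_\ep|(\Omega)\big(\lep-C_2\llep\big)-C_2\lep^{-8}.
\end{gather*}
The constant $C_2$ depends only on $C_0$ and $\Omega$.
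\end{theoremm}

We restrict $\nu_\ep$ to $\Omega$, which does not change its action on fields normal on $\partial\Omega$. We then decompose $\nu_\ep/2\pi$ into arcs and loops without loss of mass.

Let $(u,A)$ be a minimizer. Then $|u|\le1$ by truncation, and comparison with the Meissner state shows that Theorem \ref{thm:roman} applies. As in the planar case \cite{SS12}, we split the energy around a mean-field minimizer. For $\sigma\ge\tau_0$, expand the squares as in \eqref{splitMF} and use $\pr{B_\sigma,H_\sigma}=\sigma M(\sigma)+\|j_\sigma\|^2$. This gives
\begin{multline*}
GL_\ep(u,A)=h^2e(\sigma)+\frac12\int_\Omega\Big(|\nabla_{A+hj_\sigma}u|^2+\frac{(1-|u|^2)^2}{2\ep^2}\Big)+\frac12\|\curl A-hH_\sigma\|^2\\
-h\pr{B_\sigma,\mu(u,A)}+\frac{h^2}2\int_\Omega(1-|u|^2)|j_\sigma|^2 .
\end{multline*}
The last term is nonnegative. By Theorem \ref{thm:structure}, $B_\sigma$ is bounded in $C^1$. So replacing $\mu(u,A)$ by $\nu_\ep$ costs $o(1)$. Replacing $\nabla_{A+hj_\sigma}u$ by $\nabla_Au$ on $S$ costs $O(\lep^2|S|^{1/2})=o(1)$. With $\tau_-=(\lep-C_2\llep)/(2h)$, we obtain for all $\sigma\ge\tau_0$
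\begin{multline}\label{lower}
GL_\ep(u,A)\ge h^2e(\sigma)+h\big(\tau_-|\nu_\ep|-\pr{B_\sigma,\nu_\ep}\big)\\
+\frac12\int_{\Omega\setminus S}|\nabla_{A+hj_\sigma}u|^2+\frac12\|\curl A-hH_\sigma\|^2-1 .
\end{multline}

\subsection{Proof of Theorem \ref{thm:meanfield}}
\begin{proof}
{\bf Step 1. Energy and fields.} We have $\tau_-\le\tau\le\tau_+$ and $\zeta:=\tau_+-\tau_-\le C\llep/h$. By Lemma \ref{lem:lip},
\[
h^2(e(\tau_+)-e(\tau_-))\le h^2\zeta M(\tau_-)\le C\E .
\]
Take $\sigma=\tau_-$ in \eqref{lower}. The three middle terms are nonnegative, the first of them by Lemma \ref{lem:calib}. Proposition \ref{prop:upper} then gives \eqref{energy}, and shows that each of these terms is at most $C\E$. Next,
\[
j(u,A)-hj_\sigma=(iu,\nabla_{A+hj_\sigma}u)-h(1-|u|^2)j_\sigma .
\]
The last term is $O(\ep\lep^2)$ in $L^2$. The first one is $O(\sqrt\E)$ in $L^2(\Omega\setminus S)$ and $O(|S|^{1/2}\lep)$ in $L^1(S)$. By Lemma \ref{lem:lip}, passing from $\tau_-$ to $\tau$ changes $hj_\sigma$ and $hH_\sigma$ by $O(\llep)=O(\sqrt\E)$ in $L^2$. Thus $j(u,A)-hj_\tau=g_1+g_2$, with
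\begin{equation}\label{fine}
\|g_1\|+\|\curl A-hH_\tau\|\le C\sqrt\E,\qquad\|g_2\|_{L^1}\le C\lep^{-6}.
\end{equation}
For a Lipschitz field $\Xi$ normal on $\partial\Omega$,
\begin{equation}\label{test}
\pr{\Xi,\mu(u,A)-h\mu_\tau}=\int_\Omega(g_1+g_2)\cdot\curl\Xi+(\curl A-hH_\tau)\cdot\Xi .
\end{equation}
This bounds the first three terms of \eqref{rates}.

\medskip\noindent
{\bf Step 2. Total length.} By \eqref{lower}, Lemma \ref{lem:calib} and Proposition \ref{prop:upper},
\[
(\tau_--\sigma)|\nu_\ep|\le h(e(\tau_+)-e(\sigma))+2/h\qquad\text{for all }\sigma\ge\tau_0 .
\]
Take $\sigma=\tau_++s$ and $\sigma=\tau_--s$, where $0<s\le\tau_--\tau_0$. By concavity of $e$,
\begin{equation}\label{length}
\frac s{s+\zeta}\,hM(\tau_++s)-\frac2{hs}\le|\nu_\ep|\le\frac{s+\zeta}s\,hM(\tau_--s)+\frac2{hs}.
\end{equation}
The choice $s=\sqrt\E/h$ is allowed, because $\sqrt\E=o(\lep)$. It gives $\zeta/s\le C$ and $hM(\tau)\zeta/s\le C\sqrt\E$. Since $M$ is Lipschitz, the last bound in \eqref{rates} follows.

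\medskip\noindent
{\bf Step 3. Individual filaments.} Step 1 gives $\sum_iD_{\tau_-}(\Gamma_i)\le C\E/h$, and all terms are nonnegative. Suppose $\tau\to\tau_*\le\Rz$. Then $B_{\tau_-}\to B_{\tau_*}$ uniformly, so $|D_{\tau_-}(\Gamma_i)-D_{\tau_*}(\Gamma_i)|\le o(1)|\Gamma_i|$. By Lemma \ref{lem:stable}, a filament that is not $\eta$-close to a line of $\LL_{\tau_*}$ has $D_{\tau_-}(\Gamma_i)\ge\frac12c_\eta|\Gamma_i|$. Summing over these filaments finishes the proof.
\end{proof}

\section{The onset of many lines and proof of Theorem \ref{thm:onset}}\label{sec:onset}

\subsection{The limiting problem}
Assume Condition \ref{cond}. Let $\Pi$ be a probability measure on a bounded subset of $H^1((0,L),\RR^2)$. Suppose that the laws $\rho_z$ of $U(z)$ under $\Pi$ have uniformly bounded densities, and let $V_z=-\frac1{2\pi}\log|\cdot|*\rho_z\in C^1(\RR^2)$. We call $\Pi$ an \emph{equilibrium} if $\Pi$-almost every $U$ minimizes over $H^1$ the action
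\[
\mathcal A_\Pi(U)=q(U)+\int_0^LV_z(U(z))\,dz .
\]

\begin{lemma}\label{lem:ellipse}
There is a smooth $Y:[0,L]\to GL_2(\RR)$ satisfying \eqref{envelope}. For any such $Y$ and any equilibrium, $\rho_z$ is the uniform probability measure on $Y(z)\DD$. Equilibria exist, so these ellipses do not depend on $Y$.
\end{lemma}

\begin{proof}
{\bf Step 1. Construction of $Y$.} Fix $\eta\in(0,1)$. For a $2\times3$ matrix function $Y\in H^1$ with columns $Y_i$, set $\Sigma_\eta=(YY^T+\eta^2)^{1/2}$ and
\[
J_\eta(Y)=\sum_{i=1}^3q(Y_i)-\frac1\pi\int_0^L\log\tr\Sigma_\eta .
\]
Since $q$ is coercive, $J_\eta$ has a minimizer, bounded in $H^1$ independently of $\eta$. Set $\Theta_\eta=\Sigma_\eta^{-1}/(2\pi\tr\Sigma_\eta)$. The Euler--Lagrange equation says that each column lies in the kernel of the quadratic form $q(U)-\int U\cdot\Theta_\eta U$.

Elements of this kernel solve a linear second order system, and the natural boundary condition determines $U'(0)$ from $U(0)$. So the kernel has dimension at most two. Multiplying $Y$ on the right by a constant orthogonal matrix, we may assume $Y_3=0$. Replacing $Y_3$ by $sU$ and expanding $J_\eta$ to order $s^2$ gives
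\[
q(U)\ge\int_0^LU\cdot\Theta_\eta U\qquad\text{for all }U .
\]
We now discard the third column.

Apply this inequality to constant $U$. Since $\tr\Theta_\eta=1/(2\pi\det\Sigma_\eta)$, we get $\int_0^L1/\det\Sigma_\eta\le C$. Moreover $|\Theta_\eta Y|^2\le C(\tr\Sigma_\eta)^{-2}\le C/\det\Sigma_\eta$. The Euler--Lagrange equation therefore bounds $Y$ in $H^2$.

Let $\eta\to0$ along a sequence for which the minimizers converge in $C^1$, and call the limit $Y$. By Fatou's lemma, $\int_0^L1/|\det Y|<\infty$. Since $\det Y$ is Lipschitz, it has no zero in $[0,L]$. Hence $\Theta_\eta\to\Theta(Y)$ uniformly, and \eqref{envelope} holds. Smoothness follows from the equation.

\medskip\noindent
{\bf Step 2. The elliptic tube is an equilibrium.} Consider an ellipse with semi-axes $a_1,a_2$ along the coordinate axes. The potential $V$ of its uniform probability measure satisfies the classical formula
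\[
\partial_iV(x)=-\frac{x_i}{2\pi}\int_{\lambda(x)}^\infty\frac{ds}{(a_i^2+s)\sqrt{(a_1^2+s)(a_2^2+s)}} .
\]
Here $\lambda=0$ inside the ellipse, and $\lambda>0$ solves $\sum_ix_i^2/(a_i^2+\lambda)=1$ outside. For $\lambda=0$ the integral equals $2/(a_i(a_1+a_2))$.

If the ellipse is $Y(z)\DD$, it follows that $V(x)+x\cdot\Theta(Y(z))x$ is constant inside and increases along rays outside. Let $\tilde\Pi$ be the law of $Y(\cdot)\omega$, with $\omega$ uniform in $\DD$, and let $\tilde\rho_z,\tilde V_z$ be its marginals and their potentials. By \eqref{envelope},
\[
\mathcal A_{\tilde\Pi}(U)\ge q(U)-\int_0^LU\cdot\Theta(Y)U+\int_0^L\tilde V_z(0)\ge\int_0^L\tilde V_z(0),
\]
with equality for $U=Y\omega$, $\omega\in\DD$. So $\tilde\Pi$ is an equilibrium.

\medskip\noindent
{\bf Step 3. Uniqueness.} Let $\Pi$ be any equilibrium. Add the inequalities $\int\mathcal A_\Pi\,d(\Pi-\tilde\Pi)\le0$ and $\int\mathcal A_{\tilde\Pi}\,d(\tilde\Pi-\Pi)\le0$. The terms in $q$ cancel, leaving
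\[
0\ge\int_0^L\!\!\int_{\RR^2}(V_z-\tilde V_z)(\rho_z-\tilde\rho_z)=\int_0^L\!\!\int_{\RR^2}|\nabla(V_z-\tilde V_z)|^2 .
\]
Hence $\rho_z=\tilde\rho_z$ for a.e.\ $z$, and for all $z$ by weak continuity.
\end{proof}

\subsection{The mean-field problem near the threshold}
Let $\de=\Rz-\tau>0$, let $\Phi$ be the total mass of $m_\tau$, and set $r=\sqrt\Phi$. Under Condition \ref{cond}, \eqref{compact} shows that for small $\de$ each line is a graph $\Gamma_{rU}$ over $[0,L]$, with $\|rU\|_{C^1}\to0$ uniformly as $\de\to0$. We let $\Pi_\tau$ be the law of $U$ under $m_\tau/\Phi$.

\begin{proposition}\label{prop:onset}
For small $\de$, we have $c\de/|\log\de|\le M(\tau)\le C\de$. Under Condition \ref{cond}, as $\de\to0$,
\begin{equation}\label{flux}
\Phi\sim\frac{4\pi\de}{|\log\de|},\qquad M(\tau)\sim L\Phi .
\end{equation}
In this case the $\Pi_\tau$ are carried by a fixed ball of $H^1$, and all their weak limits, as measures on $C^0([0,L],\RR^2)$, are equilibria.
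\end{proposition}

\begin{proof}
{\bf Step 1. General bounds.} By \eqref{geometry} and Lemma \ref{lem:lip}, $\Phi$ is comparable to $M(\tau)$, and $M(\tau)\le C\de$. By Theorem \ref{thm:structure} and \eqref{geometry}, the mass of $\mu_\tau$ in any ball of radius $s$ is at most $C\min\{s^3,\Phi s\}$. Hence \eqref{green} gives
\begin{equation}\label{potential}
|\G\mu_\tau|\le C\Phi|\log r|,\qquad|\nabla\G\mu_\tau|\le\frac{C\Phi}{r+\dist(\cdot,\supp\mu_\tau)} .
\end{equation}
Set $w=j_\tau-j_0=\curl(B_0-B_\tau)$ and
\[
Q=\|w\|^2+\|H_\tau-H_0\|^2=\pr{B_0-B_\tau,\mu_\tau}.
\]
We have $B_0-B_\tau=\G\mu_\tau-\G(H_\tau-H_0)$. By \eqref{proj}, the last term is $O(\sqrt Q)$ in $C^1$. Thus $Q\le C\Phi^2|\log r|+C\Phi\sqrt Q$, and so $Q\le C\Phi^2|\log r|$. Consequently
\begin{equation}\label{approx}
\|B_0-B_\tau-\G\mu_\tau\|_{C^1}\le C\Phi|\log r|^{1/2}=o(r),\qquad\|w\|_{L^\infty}\le Cr .
\end{equation}
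For $\ga\in\LL_{\Rz}$, Lemma \ref{lem:calib} gives $\pr{B_0-B_\tau,\ga}\ge\de|\ga|$. Therefore
\begin{equation}\label{delta}
\de\le C\Phi|\log r|=o(r).
\end{equation}
This proves the lower bound on $M(\tau)$. From now on we assume Condition \ref{cond}. Then $M(\tau)\sim L\Phi$.

\medskip\noindent
{\bf Step 2. Confinement.} Let $rU$ be small in $C^1$, and set $\psi(s,z)=\Psi(srU(z),z)$ for $0\le s\le1$. The short sides of this strip lie on $\partial\Omega$, where $B_0-B_\tau$ is normal. By Stokes' theorem,
\begin{multline}\label{compare}
D_\tau(\Gamma_{rU})-D_\tau(\Gamma_0)=D_{\Rz}(\Gamma_{rU})-\de(|\Gamma_{rU}|-L)\\
+\int_0^L\!\!\int_0^1w(\psi)\cdot(\partial_s\psi\times\partial_z\psi)\,ds\,dz .
\end{multline}
If $\Gamma_{rU}$ is a line, the left-hand side is nonpositive. By \eqref{taylor}, \eqref{approx} and \eqref{delta},
\[
cr^2\|U\|_{H^1}^2\le D_{\Rz}(\Gamma_{rU})\le Cr^2\|U\|_{H^1}.
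\]
So $\|U\|_{H^1}\le C$. All lines lie within distance $Cr$ of $\Gamma_0$, and satisfy $D_{\Rz}\le C\Phi$.

\medskip\noindent
{\bf Step 3. The flux.} By \eqref{lamination},
\[
Q=\de M(\tau)-\int D_{\Rz}\,dm_\tau=\de M(\tau)+O(\Phi^2).
\]
We now compute $Q$ in a second way. Fix $\eta>0$, and let $x$ be a point on a line, at a height $z\in[\eta,L-\eta]$. By \eqref{regular}, $G^{\mathrm r}$ contributes $O(\Phi/\eta)$ to $\G\mu_\tau(x)$. In the Newtonian part, the ball of radius $r$ around $x$ contributes $O(r^2)$, since $\mu_\tau$ is bounded. Every line $\ga$ is within $Cr$ of $\Gamma_0$ and tends to it in $C^1$. Hence, uniformly,
\[
\frac1{4\pi}\int_{\{|x-\ga(s)|>r\}}\frac{\ga'(s)\,ds}{|x-\ga(s)|}=\frac{|\log r|}{2\pi}\big(\Gamma_0'(z)+o(1)\big).
\]
Thus $\G\mu_\tau(x)=\frac1{2\pi}\Phi|\log r|(\Gamma_0'(z)+o(1))$. Integrate against $\mu_\tau$, use \eqref{potential} near the two ends, and let $\eta\to0$. With \eqref{approx}, we find $Q\sim\frac L{2\pi}\Phi^2|\log r|$. Comparing the two expressions gives $\de\sim\frac1{4\pi}\Phi|\log\Phi|$, which is \eqref{flux}.

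\medskip\noindent
{\bf Step 4. Blow-up.} Let $\Pi_\tau\rightharpoonup\Pi$ along a sequence, with marginals $\rho_z$. Fix $z\in(0,L)$, and use Cartesian coordinates centered at $\Gamma_0(z)$ with frame $D\Psi(0,z)$. After dilation by $1/r$, the line $\Gamma_{rU}$ is locally $o(1)$-close in $C^1$ to the vertical line through $U(z)$. Since $r^2=\Phi$, \eqref{lamination} gives
\[
\mu_\tau(r\,\cdot)\rightharpoonup\rho_z(y_1,y_2)\,e_3\qquad\text{locally in }\RR^3 .
\]
In particular $\rho_z\le C$, by Theorem \ref{thm:structure}.

The fields $w(r\,\cdot)/r$ are bounded and divergence-free. Their curls $(\mu_\tau-H_\tau+H_0)(r\,\cdot)$ are bounded, and $|H_\tau-H_0|\le Cr$ in $\Omega$ by \eqref{proj}. So they are precompact for locally uniform convergence. Any limit $W$ is bounded, with $\diver W=0$ and $\curl W=\rho_ze_3$. By \eqref{potential} and \eqref{approx}, $W\to0$ as $|(y_1,y_2)|\to\infty$. Liouville's theorem then gives
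\[
W=(\partial_2V_z,-\partial_1V_z,0).
\]
In particular no further extraction is needed. Note that $W\cdot(U\times e_3)=\nabla V_z\cdot U$ for horizontal $U$.

Now let $U_\tau$ be bounded in $H^1$, with $U_\tau\to U$ uniformly and $\|rU_\tau\|_{C^1}\to0$. By \eqref{taylor}, \eqref{delta} and dominated convergence in \eqref{compare},
\begin{equation}\label{limit}
\frac{D_\tau(\Gamma_{rU_\tau})-D_\tau(\Gamma_0)}{r^2}=q(U_\tau)+\int_0^L\big(V_z(U(z))-V_z(0)\big)\,dz+o(1).
\end{equation}
If $U\in\supp\Pi$, we can choose $U_\tau$ so that $\Gamma_{rU_\tau}$ is a line. Then $D_\tau(\Gamma_{rU_\tau})=0\le D_\tau(\Gamma_{rZ})$ for every smooth $Z$. Apply \eqref{limit} to both sides, and use the weak lower semicontinuity of $q$. We obtain $\mathcal A_\Pi(U)\le\mathcal A_\Pi(Z)$. By density, $\Pi$ is an equilibrium.
\end{proof}

\subsection{Proof of Theorem \ref{thm:onset}}
\begin{proof}
Let $\tau=\lep/(2h)$ and $\de=\Rz-\tau$. Then $\de\to0$, $h\de=\Rz(h-\Hc)\gg\llep$, and $N_\ep\sim2h\de/|\log\de|$.

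Take $s=\eta\de$ in \eqref{length}, with $\eta\in(0,1)$ fixed. Then $\zeta/s\to0$ and $hs\to\infty$, while $\Rz-(\tau_\pm\pm s)=(1\mp\eta+o(1))\de$. With $\eta=\frac12$, the first assertion of Proposition \ref{prop:onset} gives (1).

Assume Condition \ref{cond}. Using \eqref{flux} and then letting $\eta\to0$, we get
\[
|\nu_\ep|\sim hL\Phi\sim2\pi LN_\ep .
\]
We also have $\E\le C(N_\ep+\llep)\llep$, so $\E/h=o(N_\ep)$. By Theorem \ref{thm:meanfield}, for each $\eta>0$ the filaments that are not $\eta$-close to $\Gamma_0$ have total length $o(N_\ep)$. The others satisfy $\|\Gamma_i-\Gamma_0\|_*\le C\eta$, and their number is $(1+O(\eta)+o(1))N_\ep$. This proves (2).

Under the hypothesis of (3) we have $N_\ep\gg\llep$, and hence $\sqrt\E=o(N_\ep)$. The field $\Xi=f(x/r_\ep,z)\nabla z$ is supported in a set of volume $O(r_\ep^2)$, and $|\curl\Xi|\le C/r_\ep\le C\lep$. In particular $\|\Xi\|+\|\curl\Xi\|\le C$. By \eqref{fine} and \eqref{test},
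\[
\pr{\Xi,\mu(u,A)}=h\pr{\Xi,\mu_\tau}+o(N_\ep)=h\Phi\iint f\Big(\frac r{r_\ep}U(z),z\Big)\,dz\,d\Pi_\tau(U)+o(N_\ep).
\]
Here $h\Phi\sim2\pi N_\ep$ and $r/r_\ep\to1$. The measures $\Pi_\tau$ are tight, since balls of $H^1$ are compact in $C^0$. Proposition \ref{prop:onset} and Lemma \ref{lem:ellipse} now give (3).
\end{proof}

\section{Nondegeneracy in the case of the ball}\label{sec:ball}

\begin{proof}[Proof of Proposition \ref{prop:ball}]
By \cite[Proposition 4.1]{Rom19a} and \cite[Theorem 2]{RSS23}, the vertical diameter is the only maximizer of the isoflux problem among simple curves. Lines are simple, so $\LL_{\Rz}=\{\Gamma_0\}$. The explicit Meissner state, recalled in \cite[Section 3]{RSS23}, satisfies $\curl B_0(x)=b(|x|)\,\hat z\times x$, and $b>0$. Stokes' theorem on a vertical half-disc gives
\begin{equation}\label{ballR}
\Rz R=\int_0^Rb(z)z^2\,dz .
\end{equation}
We use rotationally symmetric tube coordinates, with $z\in[-R,R]$. A horizontal displacement $U$ shortens the range of heights by $|U(\pm R)|^2/(2R)$ at the two ends, to second order. It lowers the circulation of $B_0$ by $\frac12\int b(|z|)|U|^2$. Hence
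\[
2q(U)=\int_{-R}^R\big(\Rz|U'|^2+b(|z|)|U|^2\big)-\frac{\Rz}R\big(|U(R)|^2+|U(-R)|^2\big).
\]
For $0<z<R$, the Cauchy--Schwarz inequality gives
\[
|U(R)|^2\le\frac Rz|U(z)|^2+\frac R{R-z}|U(R)-U(z)|^2\le\frac Rz|U(z)|^2+R\int_0^R|U'|^2 .
\]
Multiply by $b(z)z^2/R^2$, integrate over $(0,R)$, and use \eqref{ballR}. Doing the same on $(-R,0)$, we obtain
\[
2q(U)\ge\int_{-R}^Rb(|z|)\Big(1-\frac{|z|}R\Big)|U|^2 .
\]
So $q$ is positive definite.

The form $q$ is invariant under rotations of $U$, and the ellipses are unique. They are therefore discs, of radius $y(z)$, and $\Theta(Y)=\mathrm{Id}/(4\pi y^2)$. By \eqref{envelope}, each entry $f$ of $Y$ solves
\[
-\Rz f''+b(|z|)f=\frac f{2\pi y^2},\qquad f'(\pm R)=\pm\frac{f(\pm R)}R .
\]
The solutions of this linear problem form a space of dimension one. Hence $Y$ is $y$ times a constant matrix, and $y$ itself solves the problem.
\end{proof}

\end{document}
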